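\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{thm}[prop]{Theorem}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{proof}{\par\noindent\textit{Proof}.}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\textit{#1}.}

\begin{document}

\title{Density estimates for superconcentrated Gaussian maxima,\\
and bounded fluctuations in $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a method for finding the true scale of the fluctuations of a Gaussian
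maximum, and for bounding its density on that scale. Our main result concerns
the Ising $p$-spin glass on $n$ spins, for any $p\geq3$ or any mixture of such
degrees. Its free energy has variance bounded uniformly in $n$, at every
temperature including zero, whereas the Borell-Sudakov inequality gives a bound
of order $n$. The density of the centered ground state energy satisfies
matching upper and lower bounds on the positive half-line. The same method
gives a criterion for optimal superconcentration of an arbitrary Gaussian
vector. It combines Mehler's formula with a doubling inequality, which turns
exponential bounds at macroscopic noise levels into sharp bounds at microscopic
ones.
\end{abstract}

{\small\noindent\textbf{Key words:} Gaussian maxima; density estimates;
superconcentration; Mehler formula; spin glasses; disorder chaos.\medskip

\noindent\textbf{2020 Mathematics Subject Classification:} 60G15; 60G70; 60H07;
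82D30.}

\section{Introduction}

Let $X=(X_t)_{t\in T}$ be a centered Gaussian vector, with covariance matrix
$K$ satisfying $K_{tt}\leq1$. Put
\[
m=E\max_{t\in T}X_t,\qquad Z=\max_{t\in T}X_t-m .
\]
The Borell-Sudakov inequality bounds each tail of $Z$ by $e^{-z^2/2}$. Nourdin
and Viens \cite{NV} refined it into upper and lower Gaussian bounds on the
density $\rho$ of $Z$, valid when all the entries of $K$ are positive. They
start from the identities
\begin{equation}\label{nv}
\rho(z)=\frac{E|Z|}{2g(z)}\exp\Big(-\int_0^z\frac{x\,dx}{g(x)}\Big),\qquad
g(z)=\int_0^\infty e^{-s}E\big(K_{t_0t_s}\,\big|\,Z=z\big)ds,
\end{equation}
where $t_s$ is the maximizer of $e^{-s}X+\sqrt{1-e^{-2s}}X'$ and $X'$ is an
independent copy of $X$. They then replace $K_{t_0t_s}$ by the smallest or the
largest entry of $K$.

For many vectors, however, $Z$ fluctuates on a scale much smaller than $1$.
Chatterjee \cite{Ch14} calls this superconcentration. To find the right scale
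one must know how quickly $t_s$ moves away from $t_0$. We answer this question
in two settings. The first requires no structure on $T$.

\begin{thm}\label{general}
Let $L\geq1$ satisfy $|T|\leq e^L$. Fix $\delta\in(0,1]$ and
$r\in[0,\delta^2/32]$, and set $N_t=\{t'\in T:K_{tt'}>r\}$. Assume that
\begin{equation}\label{hyp}
E\max_{t'\in N_t}X_{t'}\leq m-\delta\sqrt L\qquad\mbox{whenever }N_t\neq\emptyset.
\end{equation}
Put $\kappa^2=r+1/L$. There exist $c,C>0$, depending only on $\delta$, such
that for all $z\geq0$,
\begin{equation}\label{gen-conc}
\Var Z\leq C\kappa^2,\qquad P(Z\geq z)\leq Ce^{-cz/\kappa},\qquad
P(Z\leq-z)\leq Ce^{-cz^2/\kappa^2}.
\end{equation}
If moreover $K_{tt}=1$ for all $t$ and $r\leq1/L$, then $\Var Z\geq c/L$, and
$Z$ has a density $\rho$ such that, for all $z\geq0$,
\[
c\sqrt L\,e^{-C(z\sqrt L+z^2)}\leq\rho(z)\leq C\sqrt L\,e^{-c(z\sqrt L+z^2)},
\qquad\rho(-z)\leq C\sqrt L\,e^{-cLz^2}.
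\]
\end{thm}

Our main result concerns the second setting, that of mean-field spin glasses.
Let $\Sigma_n=\{-1,1\}^n$, and write
$R(\sigma,\tau)=\frac1n\sum_i\sigma_i\tau_i$ for the overlap. Fix
\[
\xi(x)=\sum_{p\geq3}a_px^p,\qquad a_p\geq0,\qquad\sum_{p\geq3}a_p=1,
\]
and let $H$ be the centered Gaussian process on $\Sigma_n$ with
$E\big(H(\sigma)H(\tau)\big)=n\,\xi(R(\sigma,\tau))$. The choice $\xi(x)=x^p$
gives the pure $p$-spin model
\[
H(\sigma)=n^{-(p-1)/2}\sum_{i_1,\ldots,i_p}g_{i_1\ldots i_p}\,
\sigma_{i_1}\cdots\sigma_{i_p},
\]
with independent standard Gaussian coefficients. The free energy at inverse
temperature $\beta$ is
\[
F=\frac1\beta\log\sum_{\sigma\in\Sigma_n}e^{\beta H(\sigma)}.
\]
For $\beta=\infty$ it is the ground state energy $M=\max H$. Finally, let $R_s$
be the overlap of two configurations drawn independently from the Gibbs
measures of $H$ and of $e^{-s}H+\sqrt{1-e^{-2s}}H'$, where $H'$ is an
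independent copy of $H$. For $\beta=\infty$, the Gibbs measure is uniform on the
maximizers.

\begin{thm}\label{main}
Fix $\xi$ as above and $\beta_0>0$. There exist $c,C>0$, depending only on $\xi$
and $\beta_0$, such that the following holds for all $n\geq1$ and all
$\beta\in[\beta_0,\infty]$.
\begin{enumerate}
\item[(i)] For all $z\geq0$,
\[
\Var F\leq C,\qquad P(F-EF\geq z)\leq Ce^{-cz},\qquad P(F-EF\leq-z)\leq Ce^{-cz^2}.
\]
\item[(ii)] We have $\Var M\geq c$, and $M-EM$ has a density $\rho$ such that,
for all $z\geq0$,
\[
c\,e^{-C(z+z^2/n)}\leq\rho(z)\leq C\,e^{-c(z+z^2/n)},\qquad\rho(-z)\leq Ce^{-cz^2}.
\]
\item[(iii)] For each $q\in(0,1]$, with constants depending also on $q$,
\[
P(|R_s|\geq q)\leq Ce^{-cn\min(s,1)}\qquad\mbox{for all }s>0 .
\]
\end{enumerate}
\end{thm}

Thus the maximum of $2^n$ correlated Gaussian variables of variance $n$ has
fluctuations of order exactly one, as it would if they were independent. Part
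(iii) says that disorder chaos sets in as soon as $s\gg1/n$; this scale is
optimal for the ground state (Remark \ref{final}).

\medskip
Let us place these statements in the literature. The equivalence between
superconcentration and chaos is due to Chatterjee \cite{Ch14}. For spin glasses
at positive temperature, his method \cite{Ch09} bounds the variance of the free
energy by $O(n/\log n)$. For the ground state, Chen, Handschy and Lerman
\cite{CHL} obtained $o(n)$ in even mixed models, and Eldan \cite{El} proved
chaos without the parity assumption. We know of no earlier bound of the form
$n^{1-\varepsilon}$ for the Ising models of Theorem \ref{main} at low
temperature. Precise fluctuation results are available at high temperature
\cite{BKL}, and in an external field, where the variance has order $n$
\cite{CDP}. For pure \emph{spherical} models, Subag and Zeitouni \cite{SZ}
proved a Gumbel limit for the ground state by counting critical points. Their
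argument relies on the one-step replica symmetry breaking picture of those
models. On the cube, the Parisi measure at zero temperature has infinite support
\cite{ACZ}. Our proof uses neither the Parisi formula nor a count of local
maxima.

Theorem \ref{general} is closest to a criterion of Chatterjee \cite{Ch14},
which Tanguy \cite{Ta} extended to exponential tails. That criterion asks for a
covering of $T$, of bounded multiplicity, such that any two $r$-correlated
indices lie in a common set. Such coverings exist for fields on $\R^d$ with $d$
fixed, but in general not on high-dimensional index sets. Condition (\ref{hyp})
needs no covering. Ding, Eldan and Zhai \cite{DEZ} proved general lower bounds
on the variance, and upper bounds for vectors whose expected maximum is nearly
$\sqrt{2\log|T|}$. General upper bounds on the density of a Gaussian maximum can
be found in \cite{CCK} and \cite{Vi}.

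\medskip
We now describe the method. Let $\pi(s)$ be the probability that the maximizers
at noise levels $0$ and $s$ are close. Two independent perturbations at level
$s$ of the same vector differ by a noise of level $2s$. If both of their
maximizers are close to the original one, the Cauchy-Schwarz inequality forces
them to be correlated with each other, though perhaps more weakly. Suppose that
such intermediate correlations are exponentially unlikely. Then
\begin{equation}\label{idea}
\pi(2s)\geq a\,\pi(s)^2-e^{-cn}
\end{equation}
for a constant $a>0$. Iterating (\ref{idea}) turns the single estimate
$\pi(s_0)\leq e^{-cn}$, at some large fixed $s_0$, into $\pi(s)\leq Ce^{-c'ns}$
for all smaller $s$. Its integral is $O(1/n)$, which is what Mehler's formula
requires.

Inequality (\ref{idea}) plays the part that log-convexity in $s$ plays in
\cite{Ch09}. Its advantage is that it applies to an indicator of closeness,
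which is not a positive definite kernel. The absence of intermediate overlaps is
a form of the overlap gap property, familiar from Parisi measures \cite{AC} and
from the study of algorithms \cite{CGPR}. We need it uniformly in the
temperature and the noise, and on scales that shrink with $n$. We obtain it from
a convex comparison inequality of Harg\'e \cite{Ha}, together with the fact that
slices of the cube carry less energy than the whole cube. The latter fact is
also central in \cite{El}.

Section 2 collects the Gaussian tools. Section 3 proves the doubling lemma and
all the concentration statements. Section 4 derives the density estimates.

\section{Some elements of Gaussian analysis}

Throughout, $G,G',G''$ are independent standard Gaussian vectors in $\R^d$, with
law $\gamma$, and
\[
G_s=G^+=e^{-s}G+\sqrt{1-e^{-2s}}\,G',\qquad G^-=e^{-s}G+\sqrt{1-e^{-2s}}\,G''.
\]
Given $G$, the vectors $G^+$ and $G^-$ are independent and identically
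distributed. The pair $(G^+,G^-)$ has the law of $(G,G_{2s})$.

Let $f:\R^d\to\R$ be $\ell$-Lipschitz. Mehler's formula gives
\begin{equation}\label{cov}
\Var f(G)=\int_0^\infty e^{-s}E\la\nabla f(G),\nabla f(G_s)\ra\,ds;
\end{equation}
see \cite{NV} or \cite{Ch14}. For a maximum, this is the identity
$\Var Z=Eg(Z)$ with $g$ as in (\ref{nv}). Gaussian concentration states that
\begin{equation}\label{conc}
Ee^{\lambda(f(G)-Ef(G))}\leq e^{\lambda^2\ell^2/2},\qquad
P\big(\pm(f(G)-Ef(G))\geq z\big)\leq e^{-z^2/2\ell^2}.
\end{equation}
If $f$ is also convex, then
\begin{equation}\label{pv}
P\big(f(G)\leq Ef(G)\big)\geq\tfrac12,\qquad
P\big(f(G)\leq Ef(G)-x\sqrt{\Var f(G)}\big)\leq e^{-cx^2}\quad(x>1).
\end{equation}
The first inequality is due to Kwapie\'n \cite{Kw}. The second, in which $f$ is
nonconstant and $c$ is absolute, is due to Paouris and Valettas \cite{PV}.

Harg\'e's inequality \cite{Ha} concerns a random vector $U$ with a log-concave
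density with respect to $\gamma$. For every convex $\Psi:\R^d\to\R$,
\begin{equation}\label{harge}
E\Psi(U-EU)\leq E\Psi(G).
\end{equation}

We also use a variant of Slepian's inequality. Let $\mathcal C$ be the class of
convex nondecreasing functions on $\R$ of at most exponential growth.

\begin{lemma}\label{slep}
Let $S$ be finite, let $0<\beta<\infty$, and put
$\Phi(x)=\beta^{-1}\log\sum_{\tau\in S}e^{\beta x_\tau}$. Let $U,V$ be centered
Gaussian vectors in $\R^S$, and set $D=\mathrm{Cov}\,V-\mathrm{Cov}\,U$. Assume
that $E(U_\tau-U_{\tau'})^2\leq E(V_\tau-V_{\tau'})^2$ for all $\tau,\tau'$, and
that $\sum\mu_\tau\mu_{\tau'}D_{\tau\tau'}\geq0$ for every probability vector
$\mu$. Then $E\varphi(\Phi(U))\leq E\varphi(\Phi(V))$ for all
$\varphi\in\mathcal C$.
\end{lemma}

\begin{proof}
We may take $\varphi$ smooth and $U,V$ independent. By Gaussian integration by
parts, the derivative of
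$t\mapsto E\varphi(\Phi(\sqrt t\,V+\sqrt{1-t}\,U))$ equals
\[
\frac12E\sum_{\tau,\tau'}\mu_\tau\mu_{\tau'}
\Big(\frac\beta2\,\varphi'(\Phi)\big(D_{\tau\tau}+D_{\tau'\tau'}-2D_{\tau\tau'}\big)
+\varphi''(\Phi)D_{\tau\tau'}\Big),
\]
where $\mu=\nabla\Phi$ is a probability vector. This is nonnegative.
\end{proof}

\section{Concentration inequalities}

\subsection{A doubling lemma}

\begin{lemma}\label{doubling}
Let $y:(0,\infty)\to[0,1]$ be measurable, and let $s_0,\ell>0$. Assume that
\[
y(s)\leq e^{-\ell}\quad\mbox{for }s\geq s_0,\qquad
y(s)^2\leq y(2s)+e^{-\ell}\quad\mbox{for }s<s_0.
\]
Then $y(s)\leq2\exp\big(-\ell\min(1,s/2s_0)\big)$ for all $s>0$. In particular,
\[
\int_0^\infty e^{-s}y(s)\,ds\leq\frac{4s_0+2}{\ell}.
\]
\end{lemma}

\begin{proof}
We show by induction on $j\geq0$ that $y(s)\leq2\exp(-2^{-j}\ell)$ whenever
$s\geq2^{-j}s_0$. This is clear for $j=0$. If it holds for $j$, and
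$2^{-j-1}s_0\leq s<s_0$, then
\[
y(s)^2\leq2\exp(-2^{-j}\ell)+e^{-\ell}\leq4\exp(-2^{-j}\ell),
\]
which gives the claim for $j+1$. For $s<s_0$, the smallest admissible $j$
satisfies $2^{-j}>s/2s_0$.
\end{proof}

\subsection{First application: general Gaussian vectors}

We prove (\ref{gen-conc}). Write $X_t=\la u_t,G\ra$ with $|u_t|\leq1$. After
deleting repetitions, the $u_t$ are distinct. Then
$Y(x)=\max_t\la u_t,x\ra$ is attained at a unique index $t(x)$ for almost every
$x$, and $\nabla Y(x)=u_{t(x)}$. When $N_t\neq\emptyset$, put
$Y_t(x)=\max_{t'\in N_t}\la u_{t'},x\ra$. Set
\[
b=\delta\sqrt L,\qquad\theta_0=e^{-b^2/32},\qquad\eta=\delta/4,\qquad
s_0=\log(4/\delta).
\]
For a Borel set $A\subset\R^d$, define
\[
\pi_A(s)=P\big(G\in A,\ G_s\in A,\ t(G_s)\in N_{t(G)}\big).
\]

\step{Step 1: Large noise} We claim that $\pi_A(s)\leq3\theta_0$ for
$s\geq s_0$. If $t(G_s)\in N_{t(G)}$, then
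\[
Y(G_s)\leq e^{-s}Y(G)+\sqrt{1-e^{-2s}}\,Y_{t(G)}(G'),
\]
and $m\geq b$ by (\ref{hyp}). Recall that $G'$ is independent of $t(G)$. By
(\ref{conc}) and (\ref{hyp}), outside an event of probability $3\theta_0$ we have
\[
Y(G_s)>m-b/4,\qquad Y(G)<m+b/4,\qquad Y_{t(G)}(G')<m-3b/4.
\]
These inequalities imply $b/2<e^{-s}(m+b/4)$. Since $m\leq\sqrt{2L}$, this forces
$e^{-s}>\delta/4$, that is, $s<s_0$.

\step{Step 2: Nearby maximizers do not cancel} Fix $s>0$, and write
$x_w=e^{-s}x+\sqrt{1-e^{-2s}}\,w$. Define
\[
D_x=\big\{w:\ x_w\in A,\ t(x_w)\in N_{t(x)},\ Y(x_w)\geq m-b/4\big\},
\qquad\theta(x)=\gamma(D_x).
\]
Let $v(x)$ be the $\gamma$-average of $u_{t(x_w)}$ over $w\in D_x$, with
$v(x)=0$ if $\theta(x)=0$. We claim that
\begin{equation}\label{nocancel}
P\big(\theta(G)\geq\theta_0,\ |v(G)|\leq\eta\big)\leq e^{-L}.
\end{equation}
For $t\in T$, call a pair $(D,j)$ admissible if $\gamma(D)\geq\theta_0$ and
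$j:D\to N_t$ is a measurable map with
$|E(u_{j(G')}\,|\,G'\in D)|\leq\eta$. If admissible pairs exist, put
\[
\Phi_t(x)=\sup_{(D,j)}E\big(\la u_{j(G')},x_{G'}\ra\,\big|\,G'\in D\big).
\]
This is a supremum of affine functions of $x$ with slopes of norm at most
$\eta$, so it is $\eta$-Lipschitz. By Jensen's inequality, for $\lambda>0$,
\[
\Phi_t(x)\leq\lambda^{-1}\log\big(\theta_0^{-1}Ee^{\lambda Y_t(x_{G'})}\big).
\]
Take $\lambda=b/4$ and average over $x$. Jensen's inequality and (\ref{conc})
give
\[
E\Phi_t(G)\leq\frac b8+EY_t(G)+\frac b8\leq m-\frac{3b}4.
\]
On the event in (\ref{nocancel}), the pair formed by $D_G$ and
$w\mapsto t(G_w)$ is admissible for $t=t(G)$; here $G_w$ stands for $x_w$ at
$x=G$. Hence $\Phi_{t(G)}(G)\geq m-b/4$. By (\ref{conc}) and a union bound over
$t$, this has probability at most $e^Le^{-b^2/8\eta^2}=e^{-L}$.

\step{Step 3: Doubling} Let $I$ be the indicator that $G'$ and $G''$ both
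belong to $D_G$. Write $\theta=\theta(G)$ and $v=v(G)$. By conditional
independence,
\[
E\big(\theta^2|v|^2\big)=E\big(I\,\la u_{t(G^+)},u_{t(G^-)}\ra\big)
\leq rE\theta^2+\pi_A(2s).
\]
Since $r\leq\eta^2/2$, it follows from (\ref{nocancel}) that
\[
\frac{\eta^2}2E\theta^2\leq\pi_A(2s)+E\big(\theta^2\1_{|v|\leq\eta}\big)
\leq\pi_A(2s)+2\theta_0^2 .
\]
On the other hand,
\[
\pi_A(s)\leq E\big(\1_A(G)\theta\big)+P\big(Y(G_s)<m-b/4\big)
\leq\big(\gamma(A)E\theta^2\big)^{1/2}+\theta_0.
\]
Put $a=\eta^2/4$. The last two displays give
\[
a\,\pi_A(s)^2\leq\gamma(A)\big(\pi_A(2s)+2\theta_0^2\big)+\theta_0^2.
\]
Assume that $\gamma(A)\geq\sqrt{\theta_0}$, and set $y=a\pi_A/\gamma(A)$. Then
$y(s)^2\leq y(2s)+3a\theta_0$. By Step 1, $y(s)\leq3a\sqrt{\theta_0}$ for
$s\geq s_0$. Lemma \ref{doubling} therefore applies with
$e^{-\ell}=\sqrt{\theta_0}$, that is, $\ell=\delta^2L/64$. It yields
\begin{equation}\label{piA}
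\int_0^\infty e^{-s}\pi_A(s)\,ds\leq\frac{C}{L}\,\gamma(A)
\qquad\mbox{whenever }\gamma(A)\geq e^{-\delta^2L/64}.
\end{equation}

\step{Step 4: Conclusion} By (\ref{cov}) and (\ref{piA}) with $A=\R^d$, we have
$\Var Z\leq r+C/L$. The left tail bound now follows from (\ref{pv}).

For the right tail, let $y_0\geq m$ and $h>0$, and put
\[
f=\min\big(\max(Y,y_0),y_0+h\big),\qquad A=\{Y>y_0\}.
\]
Then $E\la\nabla f(G),\nabla f(G_s)\ra\leq r\gamma(A)+\pi_A(s)$. If
$\gamma(A)\geq e^{-\delta^2L/64}$, we deduce from (\ref{cov}), (\ref{pv}) and
(\ref{piA}) that
\[
\frac{h^2}2P\big(Y(G)>y_0+h\big)\leq\Var f(G)\leq C_1\kappa^2P\big(Y(G)>y_0\big).
\]
Take $h=2\sqrt{C_1}\,\kappa$ and iterate. For every integer $j\geq0$, we get
\[
P(Z>jh)\leq\max\big(2^{-j},e^{-\delta^2L/64}\big).
\]
Since $1/\kappa\leq\sqrt L$, this proves the right tail bound for
$z\leq\sqrt L$. For $z\geq\sqrt L$, we use
$P(Z\geq z)\leq e^{-z^2/2}\leq e^{-z/2\kappa}$. \hfill$\Box$

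\begin{rem}\rm
Suppose that $K_{tt}=1$ and $|N_t|\leq|T|^\alpha$ for all $t$, with a fixed
$\alpha<1/2$. A greedy choice gives at least $|T|^{1-\alpha}$ indices with
pairwise covariances at most $r$. By the Sudakov-Fernique inequality,
\[
m\geq(1-o(1))\sqrt{2(1-r)(1-\alpha)\log|T|}.
\]
The left side of (\ref{hyp}) is at most $\sqrt{2\alpha\log|T|}$. So (\ref{hyp})
holds when $r$ is small and $T$ is large, and
$\Var Z\leq C_\alpha(r+1/\log|T|)$, whatever the graph of correlations may be.
\end{rem}

\subsection{Second application: spin glasses}

We prove parts (i) and (iii) of Theorem \ref{main}. They do not follow from
Theorem \ref{general}, since (\ref{hyp}) with a fixed $\delta$ is only available
here for $r$ of order one. The symmetry of the cube will let us reach much
smaller correlations.

We assume $\beta_0\leq\beta<\infty$. All constants will be independent of
$\beta$, so that the case $\beta=\infty$ follows by letting $\beta\to\infty$
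with $n$ fixed. Put
\[
k=3\quad\mbox{if $\xi$ is even},\qquad k=2\quad\mbox{otherwise}.
\]
In both cases, $|\xi(x)|\leq|x|^{k+1}$ on $[-1,1]$.

Write $H(\sigma)=\la u_\sigma,G\ra$, where the $u_\sigma\in\R^{\Sigma_n}$ are the
columns of the square root of the covariance matrix. The group of permutations
and sign changes of the $n$ spins acts on $\R^{\Sigma_n}$ by permuting
coordinates. This action preserves $\gamma$, and it is compatible with
$\sigma\mapsto u_\sigma$. For a nonempty $S\subset\Sigma_n$, define
\[
F_S(x)=\frac1\beta\log\sum_{\tau\in S}e^{\beta\la u_\tau,x\ra},\qquad
F(x)=F_{\Sigma_n}(x),\qquad\mu_x(\tau)=e^{\beta(\la u_\tau,x\ra-F(x))}.
\]
The functions $F_S$ are convex and $\sqrt n$-Lipschitz. We keep the notation $F$
for $F(G)$, and put $v^2=\Var F$.

Given $(G,G')$, draw $\sigma$ from $\mu_G$ and, independently, $\tau$ from
$\mu_{G_s}$. Then $R_s=R(\sigma,\tau)$, and (\ref{cov}) becomes
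\begin{equation}\label{covF}
v^2=n\int_0^\infty e^{-s}E\,\xi(R_s)\,ds.
\end{equation}
By symmetry, $\sigma$ is uniform on $\Sigma_n$. Given $\sigma$, the vector $G$
has the density $x\mapsto2^n\mu_x(\sigma)$ with respect to $\gamma$. This density
is log-concave. Let $b_\sigma=E(G\,|\,\sigma)$.

The next two lemmas compare two effects at overlap $q$ with $\sigma$.
Conditioning on $\sigma$ raises the energy there by at most about $nq^{k+1}$.
Restricting to such overlaps lowers it by at least about $nq^k$.

\begin{lemma}\label{bary}
For all $\sigma,\tau\in\Sigma_n$,
\[
|\la b_\sigma,u_\tau\ra|\leq Cn\big(|R(\sigma,\tau)|^{k+1}+n^{-(k+1)/4}\big).
\]
\end{lemma}

\begin{proof}
By symmetry, $\la b_\sigma,u_\tau\ra$ depends only on $x=R(\sigma,\tau)$. Let
$\bar u_\sigma$ be the average of $u_{\tau'}$ over the slice
$\{\tau':R(\sigma,\tau')=x\}$. Then
$\la b_\sigma,u_\tau\ra=E(\la G,\bar u_\sigma\ra\,|\,\sigma)$. This quantity and
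$|\bar u_\sigma|$ are both independent of $\sigma$. Therefore
\[
|\la b_\sigma,u_\tau\ra|\leq E\max_{\sigma'}|\la G,\bar u_{\sigma'}\ra|
\leq C\sqrt n\,|\bar u_\sigma|.
\]
Let $\tau_1,\tau_2$ be independent and uniform on the slice. Their overlap has
mean $x^2$. By Hoeffding's inequality for sampling without replacement,
$E|R(\tau_1,\tau_2)-x^2|^{k+1}\leq Cn^{-(k+1)/2}$. Hence
\[
|\bar u_\sigma|^2=nE\,\xi(R(\tau_1,\tau_2))
\leq Cn\big(|x|^{2(k+1)}+n^{-(k+1)/2}\big).
\]
\end{proof}

Split the spins into $I=\{1,\ldots,\lfloor n/2\rfloor\}$ and its complement $J$.
For $q\in(0,1]$, set
\[
S(\sigma,q)=\Big\{\tau:\ \sum_{i\in I}\sigma_i\tau_i\geq\frac{nq}4,\quad
\sum_{i\in J}\sigma_i\tau_i\geq\frac{nq}4\Big\}.
\]

\begin{lemma}\label{slice}
There is a constant $c_0\in(0,1)$ with the following property. Let $q\in(0,1]$
and $\Delta=c_0nq^k$. There is a random variable $W$, defined jointly with $F$,
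such that
\begin{equation}\label{W}
Ee^{\lambda W}\leq\exp\big(C\lambda^2\Delta^2/(nq^2)\big)\qquad(\lambda\in\R)
\end{equation}
and, for every $\sigma$, every nonempty $S\subset S(\sigma,q)$ and every
$\varphi\in\mathcal C$,
\[
E\varphi\big(F_S(G)\big)\leq E\varphi(F+W-5\Delta).
\]
\end{lemma}

\begin{proof}
By symmetry we may take $\sigma=(1,\ldots,1)$. If $k=2$, let $\chi(\tau)=1$. If
$k=3$, let $\chi(\tau)$ be the point of $[-1,1]$ nearest to
$\frac4{nq}\sum_{i\in J}\tau_i$. Put $f(\tau)=\chi(\tau)\,(\tau_i)_{i\in I}$.

\step{Step 1: Increments} We claim that, with $R=R(\tau,\tau')$,
\begin{equation}\label{incr}
|f(\tau)-f(\tau')|^2\leq\Lambda n\big(1-\xi(R)\big),\qquad
\Lambda=\Lambda_0\,q^{2-k},
\end{equation}
for a constant $\Lambda_0\geq1$. If $k=2$, the left side is at most $2n(1-R)$.
There is an odd $p$ with $a_p>0$, and
$1-\xi(R)\geq a_p(1-R^p)\geq a_p(1-R)/2$.

If $k=3$, both $f$ and $\xi$ are even, so we may assume $R\geq0$. The
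configurations differ in $D=n(1-R)/2$ places. Thus
$|\chi(\tau)-\chi(\tau')|\leq\min(2,8D/(nq))$, and the square of this quantity is
at most $16D/(nq)$. It follows that
\[
|f(\tau)-f(\tau')|^2\leq8D+32D/q\leq20\,n(1-R)/q.
\]
Since $\xi(R)\leq R$, this proves (\ref{incr}).

\step{Step 2: Adding a random field} Let $g\in\R^I$ and $\zeta\in\R$ be standard
Gaussian, independent of each other and of $H$. Put $h=q/(6\Lambda)$ and
$\alpha=(1+\Lambda h^2/2)^{1/2}$, and define
\[
U_\tau=H(\tau)+h\la g,f(\tau)\ra,\qquad V_\tau=\alpha H(\tau)+h\sqrt n\,\zeta .
\]
By (\ref{incr}), the increments of $V$ dominate those of $U$. The difference of
the covariances is
\[
(\alpha^2-1)\,n\,\xi(R)+h^2\big(n-\la f(\tau),f(\tau')\ra\big).
\]
The first term is positive semidefinite and the second has nonnegative entries.
So Lemma \ref{slep} applies on $\Sigma_n$. As
$\alpha H\leq H+(\alpha-1)M$, it gives
\[
E\varphi(\Phi(U))\leq E\varphi\big(F+(\alpha-1)M+h\sqrt n\,\zeta\big).
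\]

\step{Step 3: Removing the randomness of the field} The function
$\varphi(\Phi(U))$ is convex in $g$. By Jensen's inequality, its expectation can
only decrease if each $g_i$ is replaced by $\sqrt{2/\pi}\,\mathrm{sign}(g_i)$.
Changing the signs of spins in $I$ affects neither $\chi$ nor the law of $H$. We
may therefore take all these signs to be positive. For $\tau\in S$, we have
$\chi(\tau)=1$ and $\sqrt{2/\pi}\sum_{i\in I}\tau_i\geq nq/6$. Hence
\[
E\varphi\big(F_S(G)+hnq/6\big)\leq E\varphi(\Phi(U)).
\]
Now $\alpha-1\leq\Lambda h^2/4=hq/24$ and $EM\leq2n$, so that
$(\alpha-1)EM\leq hnq/12$. Since $\mathcal C$ is invariant under translation, the
lemma follows with
\[
5\Delta=\frac{hnq}{12}=\frac{nq^k}{72\Lambda_0},\qquad
W=(\alpha-1)(M-EM)+h\sqrt n\,\zeta.
\]
Indeed, $W$ is a centered Lipschitz function of $(G,\zeta)$, with squared
Lipschitz constant at most $2h^2n=C\Delta^2/(nq^2)$. So (\ref{W}) follows from
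(\ref{conc}).
\end{proof}

We can now exclude intermediate overlaps.

\begin{prop}\label{gap}
There is a constant $C_0\geq1$ with the following property. Let $s\geq0$ and
$0<q\leq q'\leq1$ satisfy
\begin{equation}\label{cond}
nq^2\geq C_0,\qquad C_0\,e^{-s}\big(q'^{\,k+1}+n^{-(k+1)/4}\big)\leq q^k.
\end{equation}
Then
\begin{align}
P(q\leq|R_s|\leq q')&\leq Ce^{-cnq^{2k}},\label{gap1}\\
P(q\leq|R_s|\leq q')&\leq\frac{Cv^2}{(nq^k)^2}+Ce^{-cnq^k}.\label{gap2}
\end{align}
\end{prop}

\begin{proof}
\textit{Step 1: Reduction}. Given $R_s=x$, the set of places where $\sigma$ and
$\tau$ differ is uniform among the sets of its size. So
$\sum_{i\in I}\sigma_i\tau_i$ has conditional mean $x|I|$ and variance at most
$n$, and likewise for $J$. Since $|I|,|J|\geq n/3$, Chebyshev's inequality shows
the following when $C_0$ is large. If $\pm x\geq q$, then
$\tau\in S(\pm\sigma,q)$ with conditional probability at least $1/2$.

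It therefore suffices to bound $P(\tau\in S)$, where, for either choice of sign,
\[
S=\{\tau'\in S(\pm\sigma,q):|R(\sigma,\tau')|\leq q'\}.
\]
We may assume that $S$ is nonempty; this does not depend on $\sigma$. Let
$\Delta$ be as in Lemma \ref{slice}. Since
$\mu_x(S)=e^{\beta(F_S(x)-F(x))}$, we have
\begin{equation}\label{three}
P(\tau\in S)\leq e^{-\beta_0\Delta}+P(F\leq EF-\Delta)
+P\big(F_S(G_s)\geq EF-2\Delta\big).
\end{equation}

\step{Step 2: Removing the conditioning} For $C_0$ large, Lemma \ref{bary} and
(\ref{cond}) give $e^{-s}\la b_\sigma,u_{\tau'}\ra\leq\Delta$ for all
$\tau'\in S$. Thus
\[
F_S(G_s)\leq F_S(G_s-e^{-s}b_\sigma)+\Delta.
\]
Fix $\varphi\in\mathcal C$. Conditionally on $\sigma$, apply (\ref{harge}) to the
convex function
\[
\Psi(x)=E\varphi\big(F_S(e^{-s}x+\sqrt{1-e^{-2s}}\,G')+\Delta\big).
\]
We obtain $E(\varphi(F_S(G_s))\,|\,\sigma)\leq\int\varphi(F_S+\Delta)\,d\gamma$.
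Lemma \ref{slice} then gives
\begin{equation}\label{order}
E\varphi\big(F_S(G_s)\big)\leq E\varphi(F+W-4\Delta).
\end{equation}

\step{Step 3: Two choices of $\varphi$} First take
$\varphi(x)=e^{\lambda(x-EF+2\Delta)}$. By (\ref{order}), the Cauchy-Schwarz
inequality, (\ref{conc}) and (\ref{W}), the last term of (\ref{three}) is at most
$e^{C\lambda^2n-2\lambda\Delta}$. Optimizing in $\lambda$ bounds it by
$e^{-c\Delta^2/n}$. By (\ref{conc}), the middle term obeys the same bound. This
proves (\ref{gap1}).

Next take $\varphi(x)=\Delta^{-2}(x-EF+3\Delta)_+^2$. The last term of
(\ref{three}) is at most
\[
\Delta^{-2}E(F-EF+W-\Delta)_+^2\leq\frac{2v^2}{\Delta^2}
+\frac{2E(W-\Delta)_+^2}{\Delta^2}\leq\frac{2v^2}{\Delta^2}+Ce^{-cnq^2},
\]
by (\ref{W}) and $nq^2\geq1$. The middle term is at most $v^2/\Delta^2$. This
proves (\ref{gap2}).
\end{proof}

\noindent\textit{Proof of Theorem \ref{main}, parts (i) and (iii)}. Put
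$q_0=2^{-k-2}/C_0$. Let $q_n=n^{-7/20}$ if $k=2$, and $q_n=n^{-3/10}$ if $k=3$.
In both cases $n^{-(k+1)/4}=o(q_n^k)$ and $nq_n^2\to\infty$. So, for $n$ large,
\begin{equation}\label{range}
\mbox{(\ref{cond}) holds for all $s\geq0$, when $q_n\leq q\leq q_0$ and $q'=2q$.}
\end{equation}
It suffices to treat large $n$, since $F$ is $\sqrt n$-Lipschitz and the
constants can be adjusted.

\step{Step 1: Disorder chaos} By monotonicity, we may assume in (iii) that
$q\leq q_0$. Constants in this step may depend on $q$. Put
$\pi(s)=P(|R_s|\geq q)$. Cover $[q^2/2,q]$ by finitely many intervals $[x,2x]$
with $q^2/2\leq x\leq q$. By (\ref{range}) and (\ref{gap1}),
\begin{equation}\label{macro1}
P(q^2/2\leq|R_s|\leq q)\leq Ce^{-cn}\qquad\mbox{for all }s.
\end{equation}
With $q'=1$, condition (\ref{cond}) holds for all $s\geq s_0$, where $s_0\geq1$
is a constant. Hence
\begin{equation}\label{macro2}
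\pi(s)\leq Ce^{-cn}\qquad\mbox{for }s\geq s_0.
\end{equation}

Given $(G,G',G'')$, draw $\sigma$, $\tau^+$ and $\tau^-$ independently from
$\mu_G$, $\mu_{G^+}$ and $\mu_{G^-}$. Then $R(\tau^+,\tau^-)$ has the law of
$R_{2s}$. Given $(G,\sigma)$, the configurations $\tau^+$ and $\tau^-$ are
independent and identically distributed. Let $\varepsilon^\pm$ be the sign of
$R(\sigma,\tau^\pm)$ if $|R(\sigma,\tau^\pm)|\geq q$, and $0$ otherwise. Put
$\theta=E(|\varepsilon^+|\,|\,G,\sigma)$, so that $E\theta=\pi(s)$. By the
Cauchy-Schwarz inequality in $\R^n$,
\begin{align*}
E\big(\varepsilon^+\varepsilon^-R(\tau^+,\tau^-)\,\big|\,G,\sigma\big)
&=\frac1n\big|E(\varepsilon^+\tau^+\,|\,G,\sigma)\big|^2\\
&\geq\Big(E\big(\varepsilon^+R(\sigma,\tau^+)\,\big|\,G,\sigma\big)\Big)^2
\geq q^2\theta^2 .
\end{align*}
On the other hand,
\[
\varepsilon^+\varepsilon^-R(\tau^+,\tau^-)\leq\frac{q^2}2|\varepsilon^+\varepsilon^-|
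+\1_{\{|R(\tau^+,\tau^-)|\geq q^2/2\}}.
\]
Taking expectations, we find
\[
P\big(|R_{2s}|\geq q^2/2\big)\geq\frac{q^2}2E\theta^2\geq\frac{q^2}2\pi(s)^2.
\]
By (\ref{macro1}), the left side is at most $\pi(2s)+Ce^{-cn}$. Thus
$y=q^2\pi/2$ satisfies $y(s)^2\leq y(2s)+Ce^{-cn}$. In view of (\ref{macro2}),
Lemma \ref{doubling} applies with $\ell=c'n$ when $n$ is large. This proves
(iii).

\step{Step 2: Small overlaps} Let $x$ range over the numbers $2^{-j}q_0$,
$j\geq0$, that are at least $q_n$. By (\ref{range}) and (\ref{gap2}), uniformly
in $s$,
\[
nE\big(|R_s|^{k+1}\1_{|R_s|\leq q_0}\big)\leq n(2q_n)^{k+1}
+C\sum_x\Big(\frac{v^2}{n}\,x^{1-k}+nx^{k+1}e^{-cnx^k}\Big).
\]
Our choice of $q_n$ gives $nq_n^{k+1}\leq n^{-1/20}$,
$q_n^{1-k}/n\leq n^{-2/5}$ and $nq_n^k\geq n^{1/10}$. So the right side is at most
$Cn^{-1/20}(1+v^2)$.

\step{Step 3: The variance} Insert the last bound in (\ref{covF}). We get
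\begin{equation}\label{varsplit}
v^2\leq n\int_0^\infty e^{-s}P(|R_s|\geq q_0)\,ds+Cn^{-1/20}(1+v^2).
\end{equation}
By (iii), the first term is bounded by a constant. Since $v^2$ is finite, it
follows that $v^2\leq C$ for $n$ large. The left tail bound follows from
(\ref{pv}).

\step{Step 4: The right tail} Let $\Gamma$ be independent of $G$, with the Gumbel
law $P(\Gamma\leq x)=\exp(-e^{-x})$. The density of $F+\Gamma/\beta$ at $y$ is
\[
\beta\,E\Big(e^{\beta(F-y)}\exp\big(-e^{\beta(F-y)}\big)\Big)
=\beta\,2^n\int\exp\Big(\beta\big(\la u_{\sigma_0},x\ra-y\big)
-e^{\beta(F(x)-y)}\Big)\,\gamma(dx),
\]
for any fixed $\sigma_0\in\Sigma_n$. Here we expanded $e^{\beta F}$ as a sum over
configurations and used symmetry. The integrand is jointly log-concave in
$(x,y)$. By Pr\'ekopa's theorem, $F+\Gamma/\beta$ has a log-concave density.

Its variance is at most $v^2+\pi^2/(6\beta_0^2)$. A log-concave variable deviates
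from its mean by $x$ standard deviations with probability at most $Ce^{-cx}$,
with absolute constants. Since $\Gamma$ also has exponential tails, we conclude
that $P(F-EF\geq z)\leq Ce^{-cz}$. \hfill$\Box$

\section{Density estimates}

It remains to pass from tails to densities. We use a classical monotonicity
property of Gaussian maxima, for which see \cite{CCK}.

\begin{prop}\label{density}
Let $X$, $m$ and $Z$ be as in the introduction, with $K_{tt}=1$ for all $t$. Let
$\kappa\in(0,1]$ and $B\geq1$. Assume that $\kappa m\leq B$ and that, for all
$z\geq0$,
\[
P(Z\geq z)\leq Be^{-z/(B\kappa)},\qquad P(Z\leq-z)\leq Be^{-z^2/(B\kappa^2)}.
\]
Then $Z$ has a density $\rho$. With constants depending only on $B$, we have
$\Var Z\geq c\kappa^2$ and, for all $z\geq0$,
\[
\frac c\kappa\,e^{-C(z/\kappa+z^2)}\leq\rho(z)\leq
\frac C\kappa\,e^{-c(z/\kappa+z^2)},\qquad
\rho(-z)\leq\frac C\kappa\,e^{-cz^2/\kappa^2}.
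\]
\end{prop}

\begin{proof}
\textit{Step 1: Monotonicity}. Delete repeated coordinates, so that the maximizer
is almost surely unique. Conditioning on each $X_t$ in turn shows that $\max X$
has the density
\[
\frac{e^{-y^2/2}}{\sqrt{2\pi}}\sum_{t\in T}
P\big(X_{t'}-K_{tt'}X_t\leq(1-K_{tt'})y\ \mbox{ for all }t'\neq t\big).
\]
The sum is nondecreasing in $y$. Therefore, whenever $z\leq z'$,
\begin{equation}\label{mono}
\rho(z')\geq\rho(z)\exp\Big(-m(z'-z)-\frac{z'^2-z^2}2\Big).
\end{equation}

\step{Step 2: Upper bounds} Let $z\in\R$ and $h=\kappa/(1+\kappa z_+)$. Then
$mh\leq B$, $z_+h\leq1$ and $h\leq1$. Integrating (\ref{mono}) over
$z'\in[z,z+h]$ gives
\[
\rho(z)\leq Ch^{-1}P(z\leq Z\leq z+h).
\]
For $z\leq0$, the assumed left tail bound concludes. For $z\geq0$, the assumed
right tail bound and (\ref{conc}) give
$P(Z\geq z)\leq Ce^{-c(z/\kappa+z^2)}$. The factor
$1+\kappa z\leq1+z/\kappa$ is absorbed by decreasing $c$. In particular
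$\rho\leq C/\kappa$ everywhere, which forces $\Var Z\geq c\kappa^2$.

\step{Step 3: Lower bound} By (\ref{pv}) and the left tail bound, there is a
constant $C_1$ with $P(-C_1\kappa\leq Z\leq0)\geq1/4$. So
$\rho(z_0)\geq1/(4C_1\kappa)$ for some $z_0\in[-C_1\kappa,0]$. For $z\geq0$,
(\ref{mono}) gives
\[
\rho(z)\geq\rho(z_0)\exp\big(-BC_1-Bz/\kappa-z^2/2\big).
\]
\end{proof}

To complete the proof of Theorem \ref{general}, apply Proposition \ref{density}
with $\kappa=L^{-1/2}$. Its assumptions follow from (\ref{gen-conc}) and
$m\leq\sqrt{2L}$. To prove part (ii) of Theorem \ref{main}, apply it to
$X=H/\sqrt n$ with $\kappa=n^{-1/2}$. Its assumptions then follow from part (i)
with $\beta=\infty$ and from $EM\leq2n$.

\begin{rem}\label{final}\rm
\begin{enumerate}
\item Letting $\beta\to\infty$ in (\ref{varsplit}) and using $\Var M\geq c$, we
find that
\[
\int_0^\infty e^{-s}P(|R_s|\geq q_0)\,ds\geq c/n
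\]
for the ground state, when $n$ is large. So the factor $n$ in Theorem
\ref{main}(iii) cannot be replaced by one of larger order.
\item The assumption $p\geq3$ enters through the comparison of $q^{k+1}$ in Lemma
\ref{bary} with $q^k$ in Lemma \ref{slice}. For the Sherrington-Kirkpatrick model
$\xi(x)=x^2$, conditioning raises the energy at overlap $q$ by an amount of order
$nq^2$. The argument then yields no gap, and we make no claim about that model.
\item Theorem \ref{main} shows that $M-EM$ is tight and that its subsequential
limits have bounded densities. We do not identify these limits. By analogy with
\cite{SZ}, one expects a Gumbel law, whose left tail is much lighter than the
Gaussian bound obtained here.
\end{enumerate}
\end{rem}

\end{document}
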